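\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CL}{\mathbb{C}_L}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Inn}{Inn}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\HT}{HT}
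\DeclareMathOperator{\Br}{Br}

\begin{document}

\title{The geometrically pro-$p$ metabelian Grothendieck conjecture\\ for hyperbolic curves over sub-$p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Over a sub-$p$-adic field, we prove that the dominant morphisms from a smooth variety to a hyperbolic curve correspond bijectively to the conjugacy classes of open Galois-compatible homomorphisms between their geometrically pro-$p$ $m$-step solvable fundamental groups. This holds for every $m\geq2$, apart from the known exception in which $m=2$ and the target is a once-punctured curve of genus one. With the loss of one step, it holds over any field of characteristic zero having a discrete valuation of residue characteristic $p$. We deduce the exact range of validity of the strong $m$-step solvable Grothendieck conjecture in characteristic zero.
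\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

Throughout the introduction, $k$ is a field of characteristic $0$, $p$ is a prime, and $m\geq2$. Let $X$ be a smooth, geometrically connected variety over $k$. Let $Y$ be a hyperbolic curve over $k$ of type $(g,r)$, so that $Y$ has genus $g$ and $r$ geometric cusps, with $2g-2+r>0$. We denote the \'etale fundamental groups of $X$ and $X_{\bar k}$ by $\Pi_X$ and $\Delta_X$. For a non-empty set $\Sigma$ of primes, the maximal $m$-step solvable pro-$\Sigma$ quotient of $\Delta_X$ gives an extension
\[
1\to\Delta_X^{m,\Sigma}\to\Pi_X^{(m,\Sigma)}\to G_k\to1 .
\]
We write $p$ for $\Sigma=\{p\}$, and drop $\Sigma$ when it consists of all primes. Homomorphisms to $\Pi_Y^{(m,\Sigma)}$ are called \emph{conjugate} if they are conjugate under $\Delta_Y^{m,\Sigma}$.

The field $k$ is \emph{sub-$p$-adic} if it embeds in a finitely generated extension of $\Q_p$. We call it \emph{$p$-valued} if it has a discrete valuation of residue characteristic $p$. Fields finitely generated over $\Q$ are sub-$p$-adic for all $p$, and sub-$p$-adic fields are $p$-valued.

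Grothendieck's conjecture that $\Pi_Y\to G_k$ determines $Y$ when $k$ is finitely generated was proved in \cite{Na90}, \cite{Ta97} and \cite{Mo99}. Yamaguchi asked how short a solvable quotient suffices. In characteristic $0$ his question reads as follows.

\begin{conjecture}[\cite{Ya24}]\label{conj}
Let $k$ be finitely generated over $\Q$, and let $Y_1,Y_2$ be smooth curves over $k$, with $Y_1$ hyperbolic.
\begin{enumerate}[(1)]
\item ($\mathrm W_m$) If $\Pi_{Y_1}^{(m)}\cong\Pi_{Y_2}^{(m)}$ over $G_k$, then $Y_1\cong Y_2$ over $k$.
\item ($\mathrm S_{m,n}$, for $0\le n<m$) The set $\Isom_k(Y_1,Y_2)$ maps bijectively onto the set of conjugacy classes of those $G_k$-isomorphisms $\Pi_{Y_1}^{(m-n)}\to\Pi_{Y_2}^{(m-n)}$ which lift to isomorphisms $\Pi_{Y_1}^{(m)}\to\Pi_{Y_2}^{(m)}$.
\end{enumerate}
\end{conjecture}

The best case one could ask for is $(m,n)=(2,0)$. The closest earlier results are the following three.

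\begin{theorem}[\cite{Mo99}, Theorem A$'$]\label{old1}
Let $k$ be sub-$p$-adic and $m\geq5$. For every open $G_k$-homomorphism $\Pi_X^{(m,p)}\to\Pi_Y^{(m,p)}$, the induced homomorphism $\Pi_X^{(m-3,p)}\to\Pi_Y^{(m-3,p)}$ comes from a dominant morphism.
\end{theorem}

\begin{theorem}[\cite{Ya24}, characteristic $0$ part]\label{old2}
If $Y_1$ is affine, then $\mathrm W_m$ holds for $m\geq5$ (for $m\geq4$ if $r\geq3$ and $(g,r)\neq(0,3),(0,4)$), and $\mathrm S_{m,n}$ holds for $m>n\geq4$.
\end{theorem}

\begin{theorem}[\cite{Ya26}, Theorems A and B]\label{old3}
Let $Y_1,Y_2$ be hyperbolic curves over a field $k$ finitely generated over $\Q$.
\begin{enumerate}[(1)]
\item If $Y_1$ is not of type $(1,1)$, every $G_k$-isomorphism $\Pi_{Y_1}^{(2)}\to\Pi_{Y_2}^{(2)}$ agrees on $\Delta_{Y_1}^{\ab}$ with a unique $k$-isomorphism $Y_1\to Y_2$. With three steps, this holds for all types.
\item If $Y_1,Y_2$ have genus $0$, then $\Isom_k(Y_1,Y_2)$ maps bijectively onto the set of conjugacy classes of $G_k$-isomorphisms $\Pi_{Y_1}^{(2,p)}\to\Pi_{Y_2}^{(2,p)}$.
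\end{enumerate}
\end{theorem}

The proof of Theorem \ref{old3}(1) specializes to finite fields and needs the whole profinite abelianization. Type $(1,1)$ is a true exception for $m=2$; see \cite{CD} and \cite[Remark 4.3]{Ya26}. Our main theorem uses a single prime, applies to all open homomorphisms, and loses no step.

\begin{theorem}\label{A}
Let $k$ be sub-$p$-adic, let $m\geq2$, and assume that $(m,g,r)\neq(2,1,1)$. Then the natural map
\[
\Hom_k^{\mathrm{dom}}(X,Y)\longrightarrow\Hom^{\mathrm{open}}_{G_k}\bigl(\Pi_X^{(m,p)},\Pi_Y^{(m,p)}\bigr)\big/\Inn\bigl(\Delta_Y^{m,p}\bigr)
\]
is bijective.
\end{theorem}

At the cost of one step, we can allow more fields and more primes.

\begin{theorem}\label{B}
Assume that $k$ is $\ell$-valued for every $\ell\in\Sigma$, that $m\geq2$, and that $(m,g,r)\neq(2,1,1)$. For every open $G_k$-homomorphism $\Phi:\Pi_X^{(m,\Sigma)}\to\Pi_Y^{(m,\Sigma)}$ there is a unique dominant $k$-morphism $f:X\to Y$ such that $f_*$ and $\Phi$ induce conjugate homomorphisms to $\Pi_Y^{(m-1,\Sigma)}$.
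\end{theorem}

\begin{corollary}\label{C}
Let $Y_1,Y_2$ be smooth curves over $k$, with $Y_1$ hyperbolic of type $(g,r)$, and assume that $(m,g,r)\neq(2,1,1)$.
\begin{enumerate}[(1)]
\item If $k$ is sub-$p$-adic, then $\Isom_k(Y_1,Y_2)$ maps bijectively onto the set of conjugacy classes of $G_k$-isomorphisms $\Pi_{Y_1}^{(m,p)}\to\Pi_{Y_2}^{(m,p)}$.
\item If $k$ is finitely generated over $\Q$, then $\mathrm W_m$ holds, and $\mathrm S_{m,n}$ holds for $1\le n<m$. The statement $\mathrm S_{m,0}$ is false whenever $Y_1\cong Y_2$.
\end{enumerate}
\end{corollary}

Theorem \ref{A} lowers the five steps of Theorem \ref{old1} to two, and the loss of three steps to none. It extends Theorem \ref{old3}(2) from genus $0$ to every genus, from isomorphisms to open homomorphisms, and from finitely generated to sub-$p$-adic fields. Theorem \ref{B} covers the generalized sub-$p$-adic fields of \cite{Mo03}, where isomorphisms of full pro-$p$ groups were treated. Its loss of one step is unavoidable when $|\Sigma|\geq2$ (Proposition \ref{sharp}). The method is $p$-adic, and we prove nothing in positive characteristic. As far as we know, the pro-$\ell$ metabelian statement is open there.

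The framework of the proof is Mochizuki's (\cite{Mo99}; see also \cite{Fa98}). He tests a homomorphism on a point over a $p$-adic field with imperfect residue field, transports Kummer classes by Tate's theorem, and uses differentials to make points on coverings converge. The following steps carry this out using only the first homology of abelian coverings.

\medskip\noindent\underline{Outline of the proof}
\begin{description}
\item[Step 1 (section \ref{s2}).] We take for the test field a strictly henselian field $L$ with divisible value group. Its Galois group is pro-$p$ and its Brauer group vanishes. We estimate traces and derivatives over $L$.
\item[Step 2 (subsection \ref{s31}).] Each twisted abelian covering of $Y$ attached to the test point has a zero-cycle of degree one. We take the trace of a differential form over the whole cycle. In the limit only finitely many points contribute, with weights in $\Z_p$.
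\item[Step 3 (subsections \ref{s32} and \ref{s33}).] These points define $f$, and the weights define a measure $u$ with $\Phi=uf_*$ on the commutator module. Two vanishing lemmas control what the differential forms do not see: the \'etale part of the homology, and the cusp when $r=1$.
\item[Step 4 (section \ref{s4}).] The measure $u$ is Galois invariant, which forces it to be a Dirac measure over a sub-$p$-adic field. We then pass to general $m$ and $X$.
\end{description}

\addcontentsline{toc}{section}{Notation}
\section*{Notation}

We keep the notation of the introduction and add the following.
\begin{enumerate}[(a)]
\item Homomorphisms and cohomology of profinite groups are continuous. We write $G^{[i]}$ for the $i$-th closed derived subgroup of $G$. Any homomorphism $\Pi_X\to\Pi_Y^{(m,\Sigma)}$ over $G_k$ factors through $\Pi_X^{(m,\Sigma)}$, so we usually take $\Pi_X$ as the source.
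\item Curves are smooth and geometrically connected. For a curve $Z$ over an algebraically closed field, $\overline Z$ is its compactification and $\Omega(Z)$ is the space of $1$-forms on $\overline Z$ with at most simple poles, all at cusps. We write $J_Z$ for the generalized Jacobian for the reduced divisor of cusps, and map $Z$ to $J_Z$ by means of a base point. Then $\Omega(Z)$ is the space of invariant forms on $J_Z$, and $H_1(Z):=H_1(Z,\Z_p)=T_pJ_Z$.
\item For $A\cong\Z_p^d$, we regard elements of $\Z_p[[A]]$ as $\Z_p$-valued measures on $A$. The \emph{mass} of an element is its augmentation.
\end{enumerate}

\section{Basic results on $\Delta_Y^{2,p}$}\label{s1}

This section collects the group theory, and the facts on differential forms, that we need.

\medskip\noindent\textbf{Notation of section \ref{s1}.} Let $Y$ be a hyperbolic curve of type $(g,r)$ over an algebraically closed field of characteristic $0$. Put $\Delta=\Delta_Y^{2,p}$, $M=M_Y=\Delta^{[1]}$, $A=\Delta/M\cong\Z_p^d$ and $\Lambda=\Z_p[[A]]$. Conjugation makes $M$ a $\Lambda$-module.

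\subsection{The commutator module}

\begin{lemma}\label{module}
\begin{enumerate}[(1)]
\item $M$ is a non-zero torsion-free $\Lambda$-module. For each non-zero $x\in M$ there is a cocycle $c:\Delta\to\Lambda$ with $c(x)\neq0$.
\item For $A'\subset A$ open, $H^i(A',\Lambda)=0$ for $i<d$, and $H^0(A',M)=H^1(A',M)=0$.
\item If $r=1$ and $g\geq2$, the kernel of $M_Y\to M_{\overline Y}$ is free of rank one over $\Lambda$, generated by a generator of an inertia group.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I\subset\Lambda$ be the augmentation ideal. Fox calculus gives the Crowell exact sequence (see \cite{Ih86}, \cite{Mor12})
\[
0\to M\to\mathcal A\to I\to0,
\]
whose first map is the restriction of a cocycle $\Delta\to\mathcal A$. Here $\mathcal A=\Lambda^d$ if $r>0$. If $r=0$, then $\mathcal A=\Lambda^d/\Lambda\rho$, where $\rho$ is the Fox gradient of the relator $\prod[a_i,b_i]$, with entries $\pm(a_i-1),\pm(b_i-1)$. These entries have no common factor in the factorial ring $\Lambda$. So $\mathcal A$ is always torsion-free of rank at least $2$, and linear forms separate its elements. This proves (1). Comparing the sequences for $Y$ and $\overline Y$ gives (3).

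The ring $\Lambda$ is finite free over $\Z_p[[A']]$, so the Koszul complex gives $H^i(A',\Lambda)=0$ for $i<d$. Since $d\geq2$, and $d\geq4$ if $r=0$, we get $H^0(A',\mathcal A)=H^1(A',\mathcal A)=0$. Also $H^0(A',I)=0$, and (2) follows.
\end{proof}

\begin{lemma}\label{measure}
Let $\Pi$ be a profinite group containing $\Delta$ as a normal subgroup. Let $\Gamma$ be a profinite group with a closed normal subgroup $\Gamma_0$, and let $\Phi,\Psi:\Gamma\to\Pi$ be homomorphisms that are congruent modulo $\Delta$. Assume that they map $\Gamma_0$ onto open subgroups of $\Delta$ and are congruent modulo $M$ on $\Gamma_0$. Assume that $\Phi=u\Psi$ on $\cN=\Gamma_0\cap\Phi^{-1}(M)$, for some $u\in\Lambda$ of mass one.
\begin{enumerate}[(1)]
\item After conjugating $\Psi$ by an element of $\Delta$, and translating $u$ accordingly, $\Phi\equiv\Psi\pmod M$ on $\Gamma$ and $u$ is $\Gamma$-invariant.
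\item If every non-zero element of $A$ has an infinite $\Gamma$-orbit, then $\Phi$ and $\Psi$ are conjugate under $\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\Phi(\gamma)\equiv b(\gamma)\Psi(\gamma)\pmod M$ with $b(\gamma)\in A$. Computing $\Phi(\gamma x\gamma^{-1})$ in two ways for $x\in\cN$ gives
\[
u\cdot\Psi(\gamma x\gamma^{-1})=b(\gamma)\gamma(u)\cdot\Psi(\gamma x\gamma^{-1}).
\]
As $\Psi(\cN)$ is open in $M$, Lemma \ref{module}(1) yields $u=b(\gamma)\gamma(u)$. Thus the measure $u$ is invariant under the affine action $a\mapsto b(\gamma)+\gamma a$. Its mass is one, so each $A/p^nA$ contains an orbit of cardinality prime to $p$. The barycentre of that orbit is fixed. By compactness the action has a fixed point $a\in A$, that is, $b(\gamma)=a-\gamma a$. Conjugate $\Psi$ by a lift of $a$.

(2) Normalize as in (1). Let $B$ be a non-zero coset of $p^nA$. Choose an open subgroup of $\Gamma$ which stabilizes $B$ and acts on $A$ through a pro-$p$ group. All its orbits in $B$ are infinite. By compactness, given $j$, all its orbits in $B/p^{n'}A$ have cardinality divisible by $p^j$ once $n'$ is large. Hence $u(B)=0$, and so $u=1$. Now $\Phi\Psi^{-1}$ is a cocycle $\Gamma/\cN\to M$. The normal subgroup $\Gamma_0/\cN$ is open in $A$, so $H^1(\Gamma/\cN,M)=0$ by Lemma \ref{module}(2) and inflation--restriction.
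\end{proof}

\subsection{Logarithmic forms}

\begin{lemma}\label{forms}
Assume that $(g,r)\neq(1,1)$; equivalently, that $\dim\Omega(Y)\geq2$. Let $Y'\to Y$ be a connected finite \'etale covering with abelian Galois group $G$.
\begin{enumerate}[(1)]
\item Two non-constant morphisms $f_1,f_2$ from a curve to $Y$ are equal if $f_1^*=f_2^*$ on $\Omega(Y)$. In particular, they are equal if they induce the same homomorphism to $A$.
\item For each character $\chi$ of $G$, at least one of $\chi,\chi^{-1}$ occurs in $\Omega(Y')$. If $G$ is a $p$-group and the base field contains $\Z_p$, then $\Z_p[G]$ acts faithfully on $\Omega(Y')$.
\item If $r\neq1$, every $\eta\in\Omega(Y')$ satisfies an equation $\eta^e+P_1\eta^{e-1}+\dots+P_e=0$ with $P_i\in\operatorname{Sym}^i\Omega(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two maps to $J_Y$ differ by a constant. Translation by this constant preserves the closure of the image of $Y$, which is birational to $Y$. So $f_1=\sigma f_2$ for an automorphism $\sigma$ of $\overline Y$ acting trivially on $\Omega(Y)$. If $g\geq2$, then $\overline Y/\langle\sigma\rangle$ has genus $g$, so $\sigma=1$. Otherwise $r\geq2$, and residues show that $\sigma$ fixes every cusp. Then $\sigma=1$, because either $g=0$ and $r\geq3$, or $g=1$ and $\sigma$ is a translation. For the last assertion, a homomorphism of semi-abelian varieties is determined by its effect on Tate modules.

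(2) By the Euler characteristic formula, $\chi$ occurs in $H^1_{\mathrm{dR}}(Y')$ at least $2g-2+r$ times. The quotient $H^1_{\mathrm{dR}}(Y')/\Omega(Y')$ is dual to a subspace of $\Omega(Y')$, which gives the first claim. If $\chi$ has $p$-power order, then $\chi$ and $\chi^{-1}$ are conjugate over $\Q_p$, which gives the second.

(3) Since $r\neq1$, the space $\Omega(Y)$ generates the ample sheaf of logarithmic forms on $\overline Y$, and hence its pullback, the corresponding sheaf on $\overline{Y'}$. The section ring of the latter is therefore finite over $\operatorname{Sym}\Omega(Y)$.
\end{proof}

\section{Kummer classes over a strictly henselian field}\label{s2}

Here we introduce the test field, and show that Galois-equivariant maps of Tate modules respect Kummer classes and their derivatives.

\medskip\noindent\textbf{Notation of section \ref{s2}.}
\begin{itemize}
\item $K$ is a complete discretely valued field of characteristic $0$ with algebraically closed residue field of characteristic $p$, and $C$ is the completion of $\overline K$. For varieties over $\overline K$, spaces of forms are taken over $C$. A map or class is \emph{potentially} equivariant or invariant if it is so under an open subgroup of $G_K$.
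\item $L$ is the completion of the strict henselization of $C(t)$ for the Gauss valuation. Its finite extensions are taken in a fixed algebraic closure $\overline L$, whose completion is $\CL$.
\item The derivation $\partial=d/dt$ extends continuously to $L$, preserving $\cO_L$, and then uniquely to $\overline L$. For $L'/L$ finite, put $\nu(L')=\sup\{|\partial b|:b\in\cO_{L'}\}\geq1$.
\item For a point $y\in Z(L')$ of a smooth $C$-variety and a $1$-form $\eta$ regular at $y$, put $\eta[y]=\langle y^*\eta,\partial\rangle\in L'$. Thus $(h\,dx)[y]=h(y)\,\partial(x(y))$.
\item A point $\xi$ of a curve $Z$ is \emph{moving} if $\eta[\xi]\neq0$ for some $\eta$. It then lies over the generic point of $Z_C$, and $\eta[\xi]\neq0$ for all $\eta\neq0$. Every curve has moving $L$-points: take a local parameter $x$ at a $C$-point and solve $x(\xi)=p^ct$ with $c$ large.
\end{itemize}

\subsection{The field $L$}

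\begin{lemma}\label{trace}
We have $\Br(L)=0$. Every finite extension $L'/L$ has $p$-power degree and value group $|C^\times|$. Moreover $\nu(L')\in|C^\times|$, and for $b\in L'$,
\[
|\partial b|\le\nu(L')|b|,\qquad|\Tr_{L'/L}(b)|\le|b|/\nu(L').
\]
\end{lemma}

\begin{proof}
The field $L$ has the same Galois group as an algebraic extension of $C(t)$, so $\Br(L)=0$ by Tsen's theorem. The Gauss valuation on $C(t)$ is defectless by the Grauert--Remmert stability theorem (see \cite{Ku10}), and hence $L$ is defectless. Its value group is divisible, and its residue field is separably closed with $p$-basis $\{t\}$. Thus $[L':L]$ is the degree of the residue extension, which is purely inseparable and simple. Lifting a generator, we get $\cO_{L'}=\cO_L[\theta]$.

Let $F$ be the minimal polynomial of $\theta$. Differentiating $F(\theta)=0$ gives
\[
\nu(L')=\max(1,|\partial\theta|)\le|F'(\theta)|^{-1}.
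\]
Euler's formula gives $\Tr(F'(\theta)^{-1}\cO_{L'})\subset\cO_L$. Both inequalities follow after scaling $b$ by an element of $C$.
\end{proof}

\begin{lemma}\label{conv}
Let $Z$ be a proper curve over $C$ and $h\in C(Z)$ non-constant. Let $y_n\in Z(L_n)$, with $L_n/L$ finite, and assume that $h(y_n)\to h_0\in L$. After passing to a subsequence, there is a point $w$, rational over every $L_n$, such that $h(w)=h_0$ and
\[
|\eta[y_n]-\eta[w]|/\nu(L_n)\to0
\]
for every rational form $\eta$ on $Z$ that is regular at $w$.
\end{lemma}

\begin{proof}
The morphism $h$ is finite. By continuity of roots, a subsequence converges in $Z(\CL)$ to a point $w$ of the fibre over $h_0$. The group $G_L$ acts by isometries and $w$ has finitely many conjugates. So for large $n$, an element fixing $y_n$ fixes $w$. Write $\eta=a\,dx$ with $a,x\in C(Z)$ regular at $w$. Then
\[
\eta[y_n]-\eta[w]=(a(y_n)-a(w))\,\partial(x(y_n))+a(w)\,\partial(x(y_n)-x(w)),
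\]
and Lemma \ref{trace} applies.
\end{proof}

\subsection{Kummer classes and their derivatives}

Let $B$ be a semi-abelian variety over $\overline K$. We use Raynaud's uniformization \cite[\S4.2]{Ra94}. Over a sufficiently large finite extension $K'/K$, we have $B^{\mathrm{an}}=E^{\mathrm{an}}/\Gamma$, where $\Gamma$ is a constant lattice and $E$ is the generic fibre of an extension $\cB$ of an abelian scheme over $\cO_{K'}$ by a split torus.

Let $\cG$ be the connected part of $\cB[p^\infty]$, and put $T_p^\circ B=T_p\cG\subset T_pB$. The group $E(K')$ is generated by $\cB(\cO_{K'})$ and the points of the torus. Hence $T_pB/T_p^\circ B$ is unramified, and $G_{K'}$ acts trivially on it. The space $\omega_B$ of invariant forms on $B$ is identified with those of $\cB$ and $\cG$. We call a form \emph{integral} if it extends to $\cB_{\cO_C}$.

\begin{definition}
A homomorphism $\phi:T_pB_1\to T_pB_2$ is \emph{admissible} if its restriction to $T_p^\circ B_1$ comes from a homomorphism $\cG_1\to\cG_2$ over $\cO_C$. We then write $\phi^*:\omega_{B_2}\to\omega_{B_1}$ for the induced map.
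\end{definition}

The rule $\phi\mapsto\phi^*$ is functorial and $\Z_p$-linear. It extends the usual pullback by homomorphisms of semi-abelian varieties.

\begin{lemma}\label{tate}
\begin{enumerate}[(1)]
\item Every homomorphism $\tau:T_pB\to\Z_p(1)=T_p\mathbb G_m$ is admissible. The linear map $\HT:\Hom(T_pB,C(1))\to\omega_B$ extending $\tau\mapsto\tau^*(dz/z)$ induces an isomorphism $\Hom_{G_{K'}}(T_pB,C(1))\otimes_{K'}C\cong\omega_B$.
\item A potentially equivariant homomorphism $\phi:T_pB_1\to T_pB_2$ is admissible. If its image is open, then $\phi^*$ is injective. If $\phi^*=0$, then $\phi(T_p^\circ B_1)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Admissibility is Cartier duality. The isomorphism follows from the Hodge--Tate decomposition of $T_p\cG$ and from $H^0(K',C(1))=H^1(K',C(1))=0$ \cite{Tat67}.

(2) By Tate's theorem \cite[Theorem 4]{Tat67}, the Tate module functor is fully faithful on $p$-divisible groups over $\cO_{K'}$. There is no non-zero map from a connected group to an \'etale one. Hence $\phi$ maps $T_p^\circ B_1$ to $T_p^\circ B_2$, and this map comes from $\cG_1\to\cG_2$. The injectivity follows from (1), since $\HT(\tau\phi)=\phi^*\HT(\tau)$. Finally, in characteristic $0$ a homomorphism of formal groups with zero derivative is zero.
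\end{proof}

For $b\in B(L')$, let $\kappa(b):G_{L'}\to T_pB$ be its Kummer homomorphism. If $b$ is the image in $J_Z$ of a point $y\in Z(L')$, then $\kappa(b)$ is the map $G_{L'}\to H_1(Z)$ induced by $y$, and we write $\kappa(y)$ for it.

\begin{lemma}\label{kummer}
Let $\phi:T_pB_1\to T_pB_2$ be admissible, $L'/L$ finite, $b_1\in B_1(L')$ and $n\geq1$.
\begin{enumerate}[(1)]
\item There is $b_2\in B_2(L')$ with $\kappa(b_2)\equiv\phi\kappa(b_1)\pmod{p^n}$.
\item For every such $b_2$ and every integral $\omega\in\omega_{B_2}$, we have $|\omega[b_2]-(\phi^*\omega)[b_1]|\le|p|^n\nu(L')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $R=\cO_{L'}$. As $L'$ and $C$ have the same value group, uniformization gives $B_i(L')=B_i(C)+\cB_i(R)$. Points of $B_i(C)$ have zero Kummer homomorphism and zero derivative. So we may assume that $b_1\in\cB_1(R)$. We also see that the additive function $b\mapsto\omega[b]$ is bounded by $\nu(L')$ on $B_2(L')$. Two choices of $b_2$ differ by an element of $p^nB_2(L')$, so it suffices to find one $b_2$ satisfying both (1) and the inequality.

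For a strictly henselian local $\cO_C$-algebra $R'$, there are natural isomorphisms
\[
\cB_i(R')/p^n\xrightarrow{\sim}H^1_{\mathrm{fppf}}(R',\cB_i[p^n])\xleftarrow{\sim}H^1_{\mathrm{fppf}}(R',\cG_i[p^n]).
\]
The first holds because $\cB_i$ is smooth. The second holds because the \'etale quotient of $\cB_i[p^n]$ is constant and its points lift over $\cO_C$. Thus $\phi$ defines maps $\phi_{R'}:\cB_1(R')/p^n\to\cB_2(R')/p^n$, functorial in $R'$. Any $b_2\in\cB_2(R)$ representing $\phi_R(b_1)$ satisfies (1).

Over the dual numbers, $\cB_i(R[\epsilon])=\cB_i(R)\oplus(\Lie\cB_i\otimes R)$. On the second summand, $\phi_{R[\epsilon]}$ is $\Lie(\phi)$ modulo $p^n$. Indeed, we may check this over $(R/p^n)[\epsilon]$. There this summand consists of points of $\cG_i$, on which the isomorphism above is the connecting map of $0\to\cG_i[p^n]\to\cG_i\to\cG_i\to0$, and this commutes with $\phi$.

Choose $c\in C$ with $|c|=\nu(L')^{-1}$. Functoriality for the ring homomorphism $1+\epsilon c\partial:R\to R[\epsilon]$ now gives $c\,\omega[b_2]\equiv c\,(\phi^*\omega)[b_1]\pmod{p^nR}$.
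\end{proof}

\section{The case of complete discretely valued fields}\label{s3}

In this section we construct a morphism from a homomorphism to the metabelian quotient (Theorem \ref{local}). Subsection \ref{s31} contains the main argument, and subsection \ref{s32} two auxiliary vanishing results.

\medskip\noindent\textbf{Notation of section \ref{s3}.} We keep the notation of section \ref{s2}.
\begin{itemize}
\item $X$ is a curve over $K$, and $Y$ is a hyperbolic curve over $K$ of type $(g,r)\neq(1,1)$. We assume that $p\in\Sigma$, and fix an open $G_K$-homomorphism $\Phi:\Pi_X\to\Pi_Y^{(2,\Sigma)}$.
\item $A=\Delta_Y^{1,\Sigma}$. The map $\phi:\Delta_X\to A$ is induced by $\Phi$, and $\cN=\ker\phi$. When $\Sigma=\{p\}$, we use $M$ and $\Lambda$ as in section \ref{s1}.
\item $N$ denotes a positive integer with prime factors in $\Sigma$, and $H_N\subset\Delta_Y^{2,\Sigma}$ is the inverse image of $NA$. The connected coverings of $Y_{\overline K}$ and $X_{\overline K}$ defined by $H_N$ and $\phi^{-1}(NA)$ are $Y_N$ and $X_N$. Pullbacks of forms along these coverings are left implicit.
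\item Since $H_N^{\ab}\otimes\Z_p=H_1(Y_N)$, the map $\Phi$ induces $\phi_N:H_1(X_N)\to H_1(Y_N)$. It is potentially equivariant with open image. By Lemma \ref{tate}, we obtain injections $\phi_N^*:\Omega(Y_N)\to\Omega(X_N)$, compatible with change of $N$ and with the action of $\Delta_X$.
\end{itemize}

\subsection{Zero-cycles on twisted abelian coverings}\label{s31}

\begin{proposition}\label{cycle}
Assume that $r\neq1$. Let $\xi\in X_N(L)$ be moving, and put
\[
S=\{w\in Y_N(\overline L):\omega[w]=(\phi_1^*\omega)[\xi]\text{ for all }\omega\in\Omega(Y)\}.
\]
Then $S$ is finite, and its points are algebraic over $\xi^*C(X)$. There are $u_w\in\Z_p$ $(w\in S)$ such that
\[
\sum_{w\in S}u_w=1,\qquad(\phi_N^*\eta)[\xi]=\sum_{w\in S}u_w\,\eta[w]\quad\text{for all }\eta\in\Omega(Y_N).
\]
In particular, $S$ is not empty.
\end{proposition}

\begin{proof}
Choose a basis $\omega_1,\omega_2,\dots$ of $\Omega(Y)$ consisting of integral forms, and put $a_j=(\phi_1^*\omega_j)[\xi]$ and $h=\omega_2/\omega_1$. The function $h$ is non-constant. Since $\phi_1^*$ is injective, $a_2/a_1$ is a non-constant element of $\xi^*C(X)$. Each $w\in S$ satisfies $h(w)=a_2/a_1$, which proves the first assertion. Below, $\eta$ runs through a fixed basis of $\Omega(Y_N)$ consisting of integral forms.

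\smallskip\noindent(Step 1) \emph{For each $n\geq1$ there are finitely many points $y_i\in Y_N(L_i)$ and integers $e_i$ such that $\sum_ie_i[L_i:L]=1$ and}
\begin{gather}
|\omega_j[y_i]-a_j|\le|p|^n\nu(L_i)\quad\text{for all }i,j,\label{near}\\
\Bigl|(\phi_N^*\eta)[\xi]-\sum_ie_i\Tr_{L_i/L}\eta[y_i]\Bigr|\le|p|^n.\label{sum}
\end{gather}

Put $N'=Np^n$ and $\psi=\Phi\circ\xi_*:G_L\to H_N$. The subgroup
\[
\{(\delta,\sigma)\in H_N\times G_L:\delta\equiv\psi(\sigma)\bmod H_{N'}\}
\]
defines a covering $Z\to Y_{N,L}$, which is a twisted form of $Y_{N'}$. The graph of $\psi$ gives a section $s$ of $\Pi_Z^{(1,p)}\to G_L$. This group is the geometrically pro-$p$ fundamental group of the torsor $P$ of classes of degree one under the generalized Jacobian $B$ of $Z$.

For $e\geq0$, let $P_e\to P$ be the covering defined by the subgroup generated by $p^eT_pB$ and $s(G_L)$. It is a form of multiplication by $p^e$. So $P_e$ is a $B$-torsor, and $p[P_{e+1}]=[P_e]$ in $H^1(L,B)$. A point of $P$ lifts to $P_e$ exactly when its section is conjugate to $s$ modulo $p^e$.

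Let $L'$ be the fixed field of $\psi^{-1}(H_{N'})$; its degree is a power $p^a$ of $p$. Over $L'$, we have $Z=Y_{N'}$, the point $\xi$ lifts to $\xi'\in X_{N'}(L')$, and $s$ is the homomorphism $\phi_{N'}\kappa(\xi')$. By Lemma \ref{kummer}(1), $P_e(L')\neq\emptyset$ for all $e$. Hence $p^a[P_e]=0$ for all $e$, and therefore
\[
[P_n]=p^a[P_{n+a}]=0 .
\]
So there is $z\in P(L)$ whose section is conjugate to $s$ modulo $p^n$. As $\Br(L)=0$, the point $z$ is the class of a zero-cycle $\sum e_iz_i$ of degree one on $Z$. Let $L_i$ be the residue field of $z_i$, and $y_i\in Y_N(L_i)$ its image.

Since $y_i$ lifts to $Z$, the homomorphisms $\kappa(y_i)$ and $\phi_1\kappa(\xi)$ from $G_{L_i}$ to $H_1(Y)$ are congruent modulo $p^n$. Lemma \ref{kummer}(2) gives \eqref{near}. The image $b\in J_{Y_N}(L)$ of $z$ satisfies $\kappa(b)\equiv\phi_N\kappa(\xi)\pmod{p^n}$ and $\eta[b]=\sum e_i\Tr\eta[y_i]$. The same lemma gives \eqref{sum}.

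\smallskip\noindent(Step 2) \emph{Let $\varepsilon>0$. If $n$ is large, every point $y\in Y_N(L')$, with $L'/L$ any finite extension, that satisfies $|\omega_j[y]-a_j|\le|p|^n\nu(L')$ for all $j$ has one of the following properties.}
\begin{enumerate}[(i)]
\item $\nu(L')^{-1}\le\varepsilon$, and $|\eta[y]|\le\varepsilon\nu(L')$ for all $\eta$.
\item There is $w\in S\cap Y_N(L')$ with $|\eta[y]-\eta[w]|\le\varepsilon\nu(L')$ for all $\eta$.
\end{enumerate}

Suppose that there are counterexamples $y_n\in Y_N(L_n)$ for infinitely many $n$. We may assume that $\nu(L_n)$ either tends to infinity or is bounded.

In the first case $|\omega_j[y_n]|/\nu(L_n)\to0$. By Lemma \ref{forms}(3), there is a constant $c$ with $|\eta[y]|\le c\max_j|\omega_j[y]|$ for all $y$. So (i) holds for large $n$.

In the second case $\omega_j[y_n]\to a_j$, so $h(y_n)\to a_2/a_1$. Lemma \ref{conv} gives a limit $w$ of a subsequence. It is not a cusp, since $h(w)\notin C$. As $\nu(L_n)$ is bounded, the lemma also gives $\omega_j[w]=a_j$. So $w\in S$, and (ii) holds for large $n$. Both cases are contradictory.

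\smallskip\noindent(Step 3) Apply Step 2 to the points $y_i$, with $|p|^n\le\varepsilon$, and use the trace estimate of Lemma \ref{trace}. For a point of type (i), both $[L_i:L]=\Tr(1)$ and $\Tr\eta[y_i]$ have absolute value at most $\varepsilon$. For a point of type (ii), $\Tr\eta[y_i]$ is within $\varepsilon$ of $\Tr_{L_i/L}\eta[w]$. The latter is a sum of $[L_i:L]$ terms $\eta[w']$ with $w'\in S$, because $S$ is stable under $G_L$. So there are integers $u_w$ for which both required identities hold up to an error of at most $\varepsilon$. We conclude by the compactness of $\Z_p^S$.
\end{proof}

\subsection{Two vanishing lemmas}\label{s32}

In this subsection $\Sigma=\{p\}$. Differential forms see only the submodules $T_p^\circ$. The first lemma shows that nothing is lost in the limit over $N$.

\begin{lemma}\label{etale}
Let $c:\Delta_X\to\Lambda$ be a cocycle for the action through $\phi$. Assume that, for every $N$, the induced homomorphism $H_1(X_N)\to\Z_p[A/NA]$ kills $T_p^\circ J_{X_N}$. Then $c$ vanishes on $\cN$.
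\end{lemma}

\begin{proof}
Fix $a\in A$, and consider only $N$ with $NA\subset\phi(\Delta_X)$. The coefficient of $a$ defines classes $c_N\in H^1(X_N,\Z_p)$. By Shapiro's lemma, they are compatible with the trace maps. It suffices to show that they vanish.

By hypothesis $c_N$ is potentially invariant. Its residues lie in $\Z_p(-1)$, so they vanish, and $c_N$ extends to $\overline{X_N}$. Write $J_N$ for the Jacobian of $\overline{X_N}$. By Poincar\'e duality, the $c_N$ become potentially equivariant homomorphisms $T_p\mathbb G_m\to T_pJ_N$, compatible with pushforward.

Fix $N$ and an integral form $\eta\neq0$ on $J_N$, and write $c_N^*\eta=\lambda\,dz/z$. Apply Lemma \ref{kummer}(1) to $c_{Np^n}$ and $t\in\mathbb G_m(L)$, and represent the resulting point of $J_{Np^n}(L)$ by a zero-cycle $\sum e_iy_i$ on $X_{Np^n,L}$, with residue fields $L_i$. Pushing forward to $J_N$, Lemma \ref{kummer}(2) gives
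\begin{equation}\label{lambda}
\Bigl|\lambda/t-\sum e_i\Tr_{L_i/L}\eta[y_i]\Bigr|\le|p|^n .
\end{equation}
Let $\omega$ be the image under $\phi_1^*$ of a non-zero integral form. Since $\phi_1\kappa(y_i)\equiv0\pmod{p^n}$, the same lemma gives $|\omega[y_i]|\le|p|^n\nu(L_i)$.

We claim that $\max_i|\eta[y_i]|/\nu(L_i)\to0$ as $n\to\infty$. Otherwise there is a sequence of points $y\in X_N(L')$ along which $|\eta[y]|/\nu(L')$ is bounded below and $|\omega[y]|/\nu(L')\to0$. Then the non-zero function $\omega/\eta$ tends to $0$. By Lemma \ref{conv}, a subsequence converges to a zero $w$ of this function. This is a $C$-point of $\overline{X_N}$ and $\eta$ is regular there, so $\eta[w]=0$. This contradicts Lemma \ref{conv}, and proves the claim.

Now \eqref{lambda} and Lemma \ref{trace} give $\lambda=0$. Thus $c_N^*=0$, and $c_N=0$ by Lemma \ref{tate}(2).
\end{proof}

The second lemma concerns a single cusp, which is invisible in $A$. For $K'/K$ finite, let $F\subset L$ be the completed strict henselization of $K'(t)$. It is discretely valued, its residue field has $p$-basis $\{t\}$, its completed algebraic closure is $\CL$, and $G_L\subset G_F$. Let $\cyc$ be the cyclotomic character. We use the following case of Hyodo's theorem (\cite{Hy86}; compare \cite{Fa88}).

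\begin{itemize}
\item[(H)] There is an $F$-linear isomorphism $H^1(G_F,\CL(1))\cong F\,dt$, whose composite with the natural map from $\varprojlim F^\times/(F^\times)^{p^n}=H^1(G_F,\Z_p(1))$ is $d\log$. Cup product with $\log\cyc$ is an isomorphism $H^1(G_F,\CL(1))\to H^2(G_F,\CL(1))$.
\end{itemize}

\begin{lemma}\label{cusp}
Assume that $r=1$, so that $g\geq2$, and put $M^c=\ker(M_Y\to M_{\overline Y})$. Let $\Pi_X$ act on $M^c$ through $\Phi$. Then every $\Pi_X$-equivariant homomorphism $h:\cN\to M^c$ is zero.
\end{lemma}

\begin{proof}
Let $P$ be the inverse limit of the sets of cusps of the $Y_N$. It is an $A$-torsor with a compatible action of $\Pi_X$, and $M^c=\Z_p[[P]](1)$ by Lemma \ref{module}(3). As $A$ has rank $2g\geq4$, Lemma \ref{module}(2) gives $H^i(\Delta_X/\cN,M^c)=0$ for $i\le2$. Hence $H^2(\Pi_X/\cN,M^c)=0$, and $h$ extends to a cocycle on $\Pi_X$, again denoted by $h$.

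Fix $N$ and an orbit $x\subset P$ of $NA$. Choose a model $X'$ of $X_N$ over a large finite extension $K'$, such that $\Pi_{X'}\subset\Pi_X$ acts trivially on $P/NA$ and $X'(K')\neq\emptyset$. The measure of $x$ defines a class $h_x\in H^1(\Pi_{X'},\Z_p(1))$. It suffices to show that its restriction $\tau_x:H_1(X_N)\to\Z_p(1)$ is zero. Choose a moving point $\xi\in X'(F)$. Through $\xi$, the group $G=G_F$ acts on $P$, which defines a class $[P]\in H^1(G,A)$.

\smallskip\noindent(Step 1) \emph{There is a continuous $G$-equivariant map $v:P\to\CL(1)$ without zeros.}

The space $V=\Hom_{G_{K'}}(A,C(1))$ has dimension $g\geq2$ over $K'$. By (H), the $F$-linear map $V\otimes_{K'}F\to H^1(G,\CL(1))$, $\omega\mapsto\omega_*[P]$, kills some $\omega\neq0$. This means that there is an equivariant affine map $v:P\to\CL(1)$ with linear part $\omega$.

Suppose that $v$ has a zero. Then it vanishes on a $G_L$-orbit, so $\omega$ kills $A_0=\phi(\xi_*G_L)$. Thus $\omega$ is a $\CL$-linear combination of homomorphisms $\tau:A\to\Z_p(1)$ that kill $A_0$. For such a $\tau$, Lemma \ref{kummer}(2), applied to $\tau\phi_1$ with $b_2=1$, gives $(\phi_1^*\HT(\tau))[\xi]=0$. Hence $\HT(\tau)=0$. It follows that $\HT(\omega)=0$, contrary to Lemma \ref{tate}(1).

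\smallskip\noindent(Step 2) Extend the logarithm from the principal units of $F$ to a homomorphism $F^\times\to F$. Every element of $\CL^\times$ has a power which is a principal unit times an element of $F^\times$. So we obtain a continuous $G$-equivariant logarithm on $\CL^\times$. Trivialize $\Z_p(1)$ and put $l=\log v$. Then $l-\sigma l=\log\cyc(\sigma)$ in the $G$-module $\mathcal C$ of continuous functions $P\to\CL$. The characteristic function $1_x$ is $G$-invariant, so $1_x\log\cyc$ is a coboundary with values in $\mathcal C$.

Take its cup product with $\xi^*h$ under the integration pairing $\mathcal C\times\Z_p[[P]](1)\to\CL(1)$. We get $\log\cyc\cup\,\xi^*h_x=0$ in $H^2(G,\CL(1))$. By (H), $d\log(\xi^*h_x)=0$. The restriction of $\xi^*h_x$ to $G_L$ is $\tau_x\kappa(\xi)$, so Lemma \ref{kummer}(2) gives $\HT(\tau_x)[\xi]=0$. Thus $\HT(\tau_x)=0$. As $\tau_x$ is $G_{K'}$-equivariant, Lemma \ref{tate}(1) shows that $\tau_x=0$.
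\end{proof}

\subsection{The construction of the morphism}\label{s33}

\begin{theorem}\label{local}
\begin{enumerate}[(1)]
\item There is a unique dominant morphism $f:X_C\to Y_C$ inducing $\phi:\Delta_X\to A$, and it is defined over $K$.
\item If $\Sigma=\{p\}$, there is $u\in\Lambda$ of mass one such that $\Phi=uf_*$ on $\cN$.
\end{enumerate}
\end{theorem}

Replacing $f_*$ by a conjugate multiplies $u$ by an element of $A$, so (2) does not depend on that choice.

\begin{proof}
Uniqueness is Lemma \ref{forms}(1). Since $\phi$ is $G_K$-equivariant, uniqueness makes $f$ invariant under $\Aut(C/K)$, so that $f$ is defined over $K$. In Steps 1--3 we assume that $r\neq1$.

\smallskip\noindent(Step 1) Apply Proposition \ref{cycle} with $N=1$. As $\xi$ is moving, $S$ is the set of points $w$ of $Y$ over the algebraic closure of $C(X)$ such that $w^*\omega=\phi_1^*\omega$ for all $\omega\in\Omega(Y)$. This set is non-empty and Galois stable, and it has at most one element by Lemma \ref{forms}(1). We obtain a dominant morphism $f:X^\circ\to Y_C$ on a dense open subset $X^\circ\subset X_C$.

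\smallskip\noindent(Step 2) For general $N$, the set $S$ is therefore the fibre of $Y_N$ over $f(\xi)$, which is an $A/NA$-torsor. Choose $w\in S$. Let $Z$ be the component of $X_N\times_Xf^*Y_N$ through $(\xi,w)$, and $f_N:Z\to Y_N$ the projection. The point $(\xi,w)$ is moving. So Proposition \ref{cycle} gives $u_N\in\Z_p[A/NA]$ of mass one such that, as forms on $Z$,
\begin{equation}\label{identity}
\phi_N^*\eta=f_N^*u_N^*\eta\qquad(\eta\in\Omega(Y_N)).
\end{equation}
Let $\eta\neq0$ be an eigenform with character $\chi$. The left side is non-zero, and $\pi_1(X^\circ)$ acts on it by $\chi\circ\phi$. It acts on the right side by $\chi\circ f_*$. Hence $\chi\circ\phi=\chi\circ f_*$, and by Lemma \ref{forms}(2) this holds for every character $\chi$. As $N$ is arbitrary, $f$ induces $\phi$.

If a point of $X_C$ were mapped to a cusp, its inertia group in $\pi_1(X^\circ)$ would have non-trivial image in $A$, because $r\geq2$. But $\phi$ kills this group. So $f$ extends to $X_C\to Y_C$, and (1) follows.

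\smallskip\noindent(Step 3) Let $\Sigma=\{p\}$. A choice of $f_*$ gives compatible lifts $f_N:X_N\to Y_N$, and we take $w=f_N(\xi)$. By Lemma \ref{forms}(2), the identity \eqref{identity} determines $u_N$. So the $u_N$ are compatible, and define $u\in\Lambda$ of mass one. By Lemma \ref{tate}(2), the map $\phi_N-u_Nf_{N*}$ kills $T_p^\circ J_{X_N}$.

For any cocycle $c:\Delta_Y^{2,p}\to\Lambda$, the cocycle $c\circ\Phi-u\cdot(c\circ f_*)$ therefore satisfies the hypothesis of Lemma \ref{etale}. So $c(\Phi(x)-uf_*(x))=0$ for $x\in\cN$. By Lemma \ref{module}(1), this proves (2).

\smallskip\noindent(Step 4) Let $r=1$. Then $\overline Y$ is hyperbolic and has the same group $A$. The previous steps give $f:X\to\overline Y$ inducing $\phi$. It remains to prove (2) and $f(X)\subset Y$, and for this we may assume that $\Sigma=\{p\}$.

Work on $X^\circ=f^{-1}(Y)$. By (2) for $\overline Y$ and Lemma \ref{measure}(1), we can choose $f_*$ and a $\Pi_{X^\circ}$-invariant $u$ such that $\Phi\equiv f_*\pmod{M_Y}$, and such that $\Phi-uf_*$ maps $\cN$ into $M^c$. This map is $\Pi_{X^\circ}$-equivariant, so it is zero by Lemma \ref{cusp}. This is (2) for $X^\circ$.

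Suppose that $X^\circ\neq X$, and let $x\in\cN$ generate an inertia group at a point of $X\setminus X^\circ$. Then $\Phi(x)=0$. But $uf_*(x)\neq0$ by Lemma \ref{module}(1)(3). Hence $X^\circ=X$.
\end{proof}

\section{The general case}\label{s4}

We now deduce Theorems \ref{A} and \ref{B}, first for curves and then for varieties. Subsection \ref{s43} returns to Conjecture \ref{conj}.

\medskip\noindent\textbf{Notation of section \ref{s4}.} Put $\Delta=\Delta_Y^{m,\Sigma}$ and $\Pi=\Pi_Y^{(m,\Sigma)}$. For $H\subset\Delta$ open, $Y_H$ is the corresponding covering of $Y_{\bar k}$. In the first two subsections, the hypotheses are those of Theorem \ref{B}, and $\Phi:\Pi_X\to\Pi$ is an open $G_k$-homomorphism.

\subsection{Morphisms between curves}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B} when $X$ is a curve]
Let $\mathcal H$ be the set of open subgroups $H\subset\Delta$ that are normal in $\Pi$, contain $\Delta^{[m-2]}$, and are such that $Y_H$ is not of type $(1,1)$. If $m=2$, then $\mathcal H=\{\Delta\}$. If $m\geq3$, the last condition excludes at most $\Delta$ itself, because a curve of type $(1,1)$ has Euler characteristic $-1$. In both cases $\mathcal H$ is closed under intersections, and
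\[
H/H^{[2]}=\Delta_{Y_H}^{2,\Sigma}\quad(H\in\mathcal H),\qquad\bigcap_{H\in\mathcal H}H^{[i]}=\Delta^{[m-2+i]}\quad(i=1,2).
\]

\smallskip\noindent(Step 1) Suppose that two dominant morphisms induce conjugate maps to $\Pi_Y^{(m-1,\Sigma)}$. For $H\in\mathcal H$, they have lifts to $Y_H$, defined on the same covering of $X_{\bar k}$, which induce the same map to $H^{\ab}$. They are equal by Lemma \ref{forms}(1). This proves uniqueness in Theorem \ref{B} and injectivity in Theorem \ref{A}.

\smallskip\noindent(Step 2) For $H\in\mathcal H$, let $X_H\to X_{\bar k}$ correspond to $\Phi^{-1}(H)$. Over a finite extension $k'/k$, the curves $X_H$ and $Y_H$ have models for which $\Phi$ induces an open $G_{k'}$-homomorphism $\Pi_{X_H}\to\Pi_{Y_H}^{(2,\Sigma)}$. For $p\in\Sigma$, the field $k'$ is $p$-valued, so it embeds in a field $K$ as in section \ref{s2}. By Theorem \ref{local}(1), there is a unique dominant morphism $f_H:X_H\to Y_H$ over $C$ that agrees with $\Phi$ as a map to $H^{\ab}$.

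By uniqueness, $f_H$ is invariant under $\Aut(C/\bar k)$, so it is defined over $\bar k$. For the same reason it is independent of $p$, and it satisfies $\Phi(\gamma)\circ f_H\circ\gamma^{-1}=f_H$ for $\gamma\in\Pi_X$. Hence it descends to a dominant $k$-morphism $f:X\to Y$.

This morphism does not depend on $H$. Indeed, if $H'\subset H$, then $f_{H'}$ descends to a morphism $X_H\to Y_H$. Its map to the torsion-free group $H^{\ab}$ agrees with $\Phi$ on an open subgroup, hence everywhere. So this morphism is $f_H$.

\smallskip\noindent(Step 3) Fix $H$. The equivariance of $f_H$ gives a representative $f_*:\Pi_X\to\Pi$ which is congruent to $\Phi$ modulo $H$, and modulo $H^{[1]}$ on $\Delta_{X_H}$. For $\ell\in\Sigma$, pass to the quotient of $\Pi$ by the kernel of $H\to\Delta_{Y_H}^{2,\ell}$. By Theorem \ref{local}(2) for the prime $\ell$, Lemma \ref{measure} applies to $\Phi$ and $f_*$, with $\Gamma=\Pi_X$ and $\Gamma_0=\Delta_{X_H}$.

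By part (1) of that lemma, the $\ell$-component of the cocycle $\Phi f_*^{-1}:\Pi_X\to H^{\ab}$ is a coboundary. This holds for all $\ell\in\Sigma$, so $\Phi$ and $f_*$ are conjugate modulo $H^{[1]}$. As $H$ varies, the sets of conjugating elements are non-empty, closed and nested. By compactness, $\Phi$ and $f_*$ are conjugate modulo $\Delta^{[m-1]}$. This proves Theorem \ref{B}.

Now let $\Sigma=\{p\}$ and let $k$ be sub-$p$-adic. A semi-abelian variety over a sub-$p$-adic field has only finitely many rational torsion points, as one sees by specializing to a finite extension of $\Q_p$. So every non-zero element of $H^{\ab}=T_pJ_{Y_H}$ has an infinite $\Pi_X$-orbit. By Lemma \ref{measure}(2), $\Phi$ and $f_*$ are conjugate modulo $H^{[2]}$ for all $H$. By compactness they are conjugate, which proves Theorem \ref{A}.
\end{proof}

\subsection{Sources of higher dimension}

\begin{proof}[Proof of Theorems \ref{A} and \ref{B} when $d=\dim X\geq2$]
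First let $X$ be affine. Let $X'$ be the generic fibre of a general linear projection $X\to\mathbb A^{d-1}$. It is a curve over $k'=k(\mathbb A^{d-1})$, and $k'$ satisfies the same hypothesis as $k$. By the Lefschetz theorem for smooth quasi-projective varieties \cite[Part II]{GM88}, the map $\Delta_{X'}\to\Delta_X$ is surjective. So $\Phi$ induces an open $G_{k'}$-homomorphism on $\Pi_{X'}$.

The case of curves gives a dominant rational map $f$ from $X$ to $Y$, regular along $X'$. On its domain of definition $X^\circ$, it has the required relation to $\Phi$, because $\Pi_{X'}\to\Pi_{X^\circ}$ is surjective. By uniqueness for open subsets of $X'$, it is the only rational map with this property. In particular it does not depend on the projection.

The complement of $X^\circ$ is empty if $Y$ is proper, since $Y$ embeds in an abelian variety. It is empty or of pure codimension one if $Y$ is affine. In the latter case, $X'$ would meet it for a general projection. So $X^\circ=X$. For arbitrary $X$, the morphisms on affine open subsets glue by uniqueness.
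\end{proof}

\subsection{The weak and strong bi-anabelian results}\label{s43}

\begin{proposition}\label{sharp}
Let $k$ be any field of characteristic $0$, let $m\geq2$, and assume that $|\Sigma|\geq2$. Then $\Pi$ has a $G_k$-automorphism that is not induced by an automorphism of $Y$.
\end{proposition}

\begin{proof}
Choose distinct $\ell,q\in\Sigma$. Put $M=\Delta^{[m-1]}$, and let $Q\neq1$ be the pro-$q$ part of the abelian normal subgroup $\Delta^{[m-2]}/M$ of $\Pi/M$. Let $M_\ell$ be the pro-$\ell$ part of $M$. Averaging over $Q$ gives a decomposition $M=M'\oplus M''$ of $\Pi$-modules, where $M'=[Q,M_\ell]$ and $(M')^Q=0$.

In $\Pi/M''$, choose a pro-$q$ Sylow subgroup of the inverse image of $Q$. By the Frattini argument, its normalizer is a complement to $M'$. Hence $\Pi\cong M'\rtimes(\Pi/M')$. Multiplication by $1+\ell^2$ on $M'$ now defines a $G_k$-automorphism $\theta$ of $\Pi$.

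Choose an open normal subgroup $H\supset M$ of $\Delta$ such that $Q$ has non-trivial image in $\Delta/H$. Then $Q$ acts non-trivially on $H^{\ab}\otimes\Z_\ell=H_1(Y_H,\Z_\ell)$, by the Euler characteristic formula. It acts trivially on the quotient $(H/M)^{\ab}\otimes\Z_\ell$, because $[Q,H/M]$ is pro-$q$. So $M'$ has non-zero image in $H_1(Y_H,\Z_\ell)$, and $\theta$ has the eigenvalue $1+\ell^2$ there. Since $\Delta$ acts on this module through a finite group, no positive power of $\theta$ is conjugation by an element of $\Delta$. As $\Aut_k(Y)$ is finite, the proposition follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
Let $\Phi$ be an isomorphism as in (1) or (2). The geometric group of $Y_2$ is non-abelian, so $Y_2$ is hyperbolic. By Lemma \ref{tate}(2), $\dim\Omega(Y_1)=\dim\Omega(Y_2)$. So $Y_2$ is of type $(1,1)$ only if $Y_1$ is. We may therefore apply Theorem \ref{A} or Theorem \ref{B} to both $\Phi$ and $\Phi^{-1}$. By uniqueness, the resulting morphisms are mutually inverse. This proves (1), the statement $\mathrm W_m$, and the surjectivity in $\mathrm S_{m,n}$ for $n\geq1$.

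For the injectivity in $\mathrm S_{m,n}$, an automorphism of $Y_1$ acting trivially on $\Delta_{Y_1}^{\ab}$ is the identity. This is Lemma \ref{forms}(1) unless the type is $(1,1)$. In that type it holds because an automorphism of an elliptic curve is determined by its action on a Tate module. The failure of $\mathrm S_{m,0}$ is Proposition \ref{sharp}.
\end{proof}

\end{document}
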